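\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BX}{\mathbb{X}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\SI}{\mathrm{SI}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ch}{\mathrm{ch}}
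\newcommand{\td}{\mathrm{td}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\tp}{{}^{\mathrm{t}}}

\begin{document}
\title{Semi-invariant cycles and Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cup-product on the relative Chow motive of an abelian fibration with singular fibers. (a) We prove that the motivic perverse filtration of the $\mathrm{GL}_n$ Hitchin system is multiplicative over the whole Hitchin base, as conjectured by Maulik, Shen, and Yin. (b) We construct a canonical motivic perverse filtration, multiplicative modulo rational equivalence, for every $\delta$-regular weak abelian fibration with nonsingular total space. This includes all projective Lagrangian fibrations over a nonsingular base. (c) We refine the resulting motivic decomposition by supports.

The construction needs no dual fibration and no derived equivalence. It expresses the relative diagonal through the Poincar\'e bundles of the abelian varieties attached to all the strata of the base.
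\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The main theorem of Maulik, Shen, and Yin in \cite{MSY2} says that the decomposition theorem for the Hitchin system is induced by algebraic cycles. Their cycles are transported from a parabolic Hitchin system by a correspondence which does not respect the cup-product, and they left open whether the resulting filtration is multiplicative. We prove that it is. The essential input is the action of the Picard group of the spectral curves, so the method extends far beyond Higgs bundles.

\subsection{Hitchin systems}

All varieties are complex and quasi-projective, and Chow groups have rational coefficients. Let $f:M_{n,d}\to B$ be the Hitchin system for stable Higgs bundles of coprime rank $n$ and degree $d$ on a curve of genus at least $2$, and let $g$ be its relative dimension. In \cite{MSY2}, projectors $\Fp_0,\dots,\Fp_{2g}$ are constructed in the Chow group of $M_{n,d}\times_BM_{n,d}$. They cut out summands $P_kh(M_{n,d})$ of the relative Chow motive in the sense of Corti--Hanamura \cite{CH}, and these lift the perverse truncations of $Rf_*\BQ$. Put $\Fq_{k+1}=[\Delta]-\Fp_k$, and let $\Delta^{\mathrm{sm}}$ be the relative small diagonal.

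\begin{thm}[Motivic multiplicativity]\label{thm1}
For all $k,l$ we have
\[
\Fq_{k+l+1}\circ[\Delta^{\mathrm{sm}}]\circ(\Fp_k\times\Fp_l)=0\in\Chow_*(M_{n,d}\times_BM_{n,d}\times_BM_{n,d}).
\]
That is, the cup-product sends $P_kh(M_{n,d})\times P_lh(M_{n,d})$ to $P_{k+l}h(M_{n,d})$.
\end{thm}

This is \cite[Conjecture 5.2]{MSY2}. It was known over the locus of integral spectral curves.

\subsection{Ng\^o fibrations}

Let $f:X\to B$ be a projective morphism of nonsingular irreducible varieties whose fibers are connected of pure dimension $g$. Let $G\to B$ be a smooth separated commutative group scheme of finite type with connected fibers, acting on $X$ over $B$ with affine stabilizers. For a point $b$ of the scheme $B$, let $A_b$ be the maximal abelian variety quotient of $G_b$, and put $\delta(b)=g-\dim A_b$. This function is upper semicontinuous \cite[Section 5.6]{Ngo}. We call $(X,G,B)$ an \emph{Ng\^o fibration} if
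\begin{equation}\label{delta}
\delta(b)\le\codim b\quad\text{for all }b\in B.
\end{equation}
We do not require $G$ to have relative dimension $g$. Every projective Lagrangian fibration of a nonsingular symplectic variety over a nonsingular base is an Ng\^o fibration; see Section \ref{sec4.1}.

\begin{thm}[Multiplicative motivic perverse filtration]\label{thm2}
For every Ng\^o fibration there are projectors $p_0,\dots,p_{2g}=[\Delta]$ in $\Corr^0_B(X,X)$ such that the motives $P_kh(X)=(X,p_k,0)$ have the following properties.
\begin{enumerate}
\item[(a)] We have $p_l\circ p_k=p_k$ for $k\le l$. The realization of $P_kh(X)\to h(X)$ is ${}^{\Fp}\tau_{\le k+\dim B}Rf_*\BQ_X\to Rf_*\BQ_X$.
\item[(b)] The cup-product sends $P_kh(X)\times P_lh(X)$ to $P_{k+l}h(X)$.
\end{enumerate}
Consequently, the decomposition theorem lifts to a decomposition of relative Chow motives with
\[
h(X)=\bigoplus_{k=0}^{2g}h_k(X),\qquad \cup:h_k(X)\times h_l(X)\to\bigoplus_{i\le k+l}h_i(X).
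\]
\end{thm}

We set $p_k=0$ for $k<0$ and $p_k=[\Delta]$ for $k>2g$. The filtration has an intrinsic description in terms of sheaves which $G$ preserves up to a line bundle. We call these \emph{semi-invariant}; see Definition \ref{defSI}. Write $\tau_j$ for the $j$-dimensional part of the Riemann--Roch class.

\begin{thm}[Perversity of Chern classes]\label{thm3}
Let $S\to B$ have fibers of dimension at most $s$, and let $\CE$ be a semi-invariant sheaf on $X\times_BS$. Then the correspondence $\tau_{\dim X+s-k}(\CE)$ from $S$ to $X$ factors through $P_kh(X)$. The motive $P_kh(X)$ is the smallest summand of $h(X)$ with this property, so it depends only on $(X,G,B)$. Moreover, the cup-product with $c_k(T_X)$ sends $P_ih(X)$ to $P_{i+k}h(X)(k)$.
\end{thm}

\subsection{Supports}

Call $b\in B$ \emph{relevant} if equality holds in \eqref{delta}. There are finitely many relevant points. The next result answers \cite[Question 5.3]{MSY2}.

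\begin{thm}[Decomposition by supports]\label{thm4}
For every Ng\^o fibration there are decompositions $h_k(X)=\bigoplus_bh_{k,b}(X)$, indexed by the relevant points. The projector of $h_{k,b}(X)$ is supported over the closure $\overline b$, and its realization is the summand with strict support $\overline b$ of the realization of $h_k(X)$.
\end{thm}

\begin{rmk}
The conclusion of Theorem \ref{thm2} cannot be improved to $h_k\times h_l\to h_{k+l}$ in this generality: by \cite[Theorem 0.4]{BMSY}, this fails for some families of compactified Jacobians of nodal curves. The stronger statement is expected for Hitchin systems, and we do not prove it. See Section \ref{sec5}.
\end{rmk}

\subsection{Background and relations to other work}

\subsubsection{Multiplicativity}
For \emph{dualizable} abelian fibrations, Theorem \ref{thm2} is due to Maulik--Shen--Yin \cite{MSY1,MSY3}. Their hypotheses include a dual fibration, a Fourier--Mukai equivalence, and full support in the decomposition theorem. The last condition fails for the Hitchin system. Further dualizable examples are given in \cite{La,BFIM}.

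At the level of constructible sheaves, Wang--Wang--Yu \cite{WWY} proved multiplicativity for Ng\^o fibrations with $\dim X=2\dim B$, including Hitchin systems. At the same level, \cite{MSY4} constructs a multiplicative splitting for Lagrangian compactified Jacobians of integral planar curves. These results do not give relations modulo rational equivalence.

\subsubsection{Idea of the proof}
We extend the Poincar\'e bundle of $A_b$ over $\overline b$ for each relevant $b$, and use only that the extension is semi-invariant. This suffices for a Fourier vanishing, and semi-invariance is preserved by products. The main difficulty is that these kernels need not be invertible. We show by induction on supports that, taken together, they still generate the diagonal.

Several ingredients are borrowed. Lemma \ref{support} is an argument of Arinkin \cite{Ar}. The derivation of Fourier vanishing from such a bound by Adams operations, and the passage from it to projectors, follow \cite{MSY1}. Lemma \ref{local}(c) adapts Beauville's proof \cite{Be} of Bloch's nilpotence theorem \cite{Bl}. The use of intersection forms along strata is modeled on semismall maps \cite{dCM}, and Lemma \ref{cliff} is a form of Ng\^o's freeness theorem \cite{Ngo}.

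\section{Semi-invariant cycles}\label{sec1}

In this section we set up a calculus of semi-invariant sheaves and describe the fibers of $f$. A \emph{$G$-variety} is a nonsingular equidimensional quasi-projective $B$-scheme $Y$ with a $G$-action; it need not dominate $B$. The action and the projection $\mu,\pr:G\times_BY\to Y$ are smooth, and they differ by an automorphism over $G$. Correspondences are composed by the refined Gysin map of the middle factor, so the outer factors may be singular.

\subsection{Semi-invariant sheaves}

Here $f$ plays no role.

\begin{defn}\label{defSI}
Let $Y$ be a $G$-variety and $S$ a quasi-projective $B$-scheme. A coherent sheaf $\CE$ on $Y\times_BS$ is \emph{semi-invariant}, with \emph{multiplier} $\CN\in\Pic(G\times_BS)$, if
\[
\mu^*\CE\simeq\pr^*\CE\otimes\CN\quad\text{on }G\times_BY\times_BS.
\]
No cocycle condition is imposed. Let $\SI(Y,S)\subset\Chow_*(Y\times_BS)$ be the span of the classes $\tau(\CE)$ of such sheaves. Taking $S=B$ defines semi-invariant sheaves on $Y$.
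\end{defn}

\begin{lem}\label{calculus}
\begin{enumerate}
\item[(a)] The subspace $\SI(Y,S)$ is graded. It is stable under the Chern classes of $T_Y$, of semi-invariant sheaves on $Y$, and of vector bundles on $S$.
\item[(b)] It is preserved by Gysin pullback along equivariant morphisms of $G$-varieties, and by pushforward along proper ones.
\item[(c)] If $\gamma\in\SI(Y,S)$ and $\gamma'\in\SI(Y,S')$, then $\Delta_Y^!(\gamma\times\gamma')\in\SI(Y,S\times_BS')$.
\end{enumerate}
\end{lem}

\begin{proof}
Tor sheaves and higher direct images commute with the flat base changes $\mu$ and $\pr$. Hence, for semi-invariant $\CE,\CE'$ and equivariant $\phi$, the homology sheaves of
\[
L\phi^*\CE,\qquad R\phi_*\CE\ \ (\phi\text{ proper}),\qquad \CE\otimes^L_{\CO_Y}\CE'
\]
are semi-invariant. The multiplier is unchanged in the first two cases, and is the product of the multipliers in the third.

Embed $S$ as a closed subscheme of a nonsingular variety $\overline S$. Let $\ch(\CE)\in\Chow_*(Y\times_BS)$ be the localized Chern character of $\CE$ on $Y\times\overline S$, so that $\tau(\CE)=\td(Y)\td(\overline S)\ch(\CE)$; see \cite[Chapter 18]{Fu}. Let $C$ be the span of the $\ch(\CE)$ for semi-invariant $\CE$.

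The sheaf $\mathrm{Tor}_j^{Y\times\overline S}(\CE,\CE)$ is semi-invariant with multiplier $\CN^2$. So are its eigensheaves $\mathcal T_j^\pm$ for the exchange of the two factors. The class $\sum_j(-1)^j([\mathcal T_j^+]-[\mathcal T_j^-])$ is the Adams operation $\psi^2[\CE]$, and its localized Chern character is $\sum_k2^k\ch_k(\CE)$; see \cite{BMTW,KR}. (By the splitting principle for complexes, this reduces to the fact that a complex of line bundles $L_1\to L_0$ is sent to $L_1^2\to L_0^2$.) Therefore $C$ is graded.

In the same way, the ordinary Chern characters of semi-invariant sheaves on $Y$ span a graded subring of $\Chow^*(Y)$ which acts on $C$. It contains $\ch(\Omega_Y)$. Indeed, the pullback of $\Omega_B$ and the two homology sheaves of the cotangent complex of $Y/B$ are semi-invariant with trivial multiplier. Chern classes of vector bundles on $S$ also act on $C$. Thus $\td(Y)\td(\overline S)$ acts invertibly on $C$, and $C=\SI(Y,S)$. This proves (a).

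Parts (b) and (c) follow, since $\ch$ commutes with pullbacks and products, and $\tau$ commutes with proper pushforward.
\end{proof}

We will also use the resulting formula
\begin{equation}\label{RR}
\tau(\CE\otimes^L_{\CO_Y}\CE')=\td(Y)^{-1}\Delta_Y^!(\tau(\CE)\times\tau(\CE')).
\end{equation}

\begin{lem}\label{support}
Let $Y$ be projective over $B$, let $\rho:Y\times_BS\to S$ be the projection, and let $\CE$ be semi-invariant with multiplier $\CN$. At every geometric point $y$ of the support of $R^j\rho_*\CE$, the line bundle $\CN_y$ on the corresponding fiber of $G$ is torsion.
\end{lem}

\begin{proof}
By flat base change, the pullback of $R^j\rho_*\CE$ to $G\times_BS$ is isomorphic to its own twist by $\CN$. Restricting to the fiber over $y$ gives $\CO^{\oplus r}\simeq\CN_y^{\oplus r}$ with $r>0$. Now take determinants.
\end{proof}

\subsection{The fibers}

From now on $(X,G,B)$ is an Ng\^o fibration. Fix a relatively ample line bundle $\Theta$ on $X$, and define line bundles on $G\times_BX$ by
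\[
\CL=\mu^*\Theta\otimes\pr^*\Theta^{-1},\qquad \CM=\CL\otimes[-1]^*\CL^{-1},
\]
where $[-1]$ is the inversion of $G$. Both are trivial along the zero section. The \emph{position} of a geometric point $x$ of $X$ is the class $\bar x$ of $\CM_x$ in the rational Picard group of the corresponding fiber of $G$.

Fix $b\in B$, with residue field $K$. Write
\[
F=X_b,\qquad A=A_b,\qquad a=\dim A,\qquad \delta=g-a.
\]
Let $q:G_b\to A$ be the quotient map. Its kernel $H$ is connected, affine, and commutative. Let $\CP$ be the Poincar\'e bundle on $A\times\hat A$.

\begin{lem}\label{structure}
There exist a polarization $\lambda:A\to\hat A$, a finite \'etale $K$-scheme $E$, a normal $K$-scheme $V$ with a $G_b$-action, and equivariant morphisms
\[
F\xleftarrow{\ \nu\ }V\xrightarrow{\ \sigma\ }A_E:=A\times_KE
\]
with the following properties. The map $\nu$ is finite and surjective, the geometric fibers of $\sigma$ are irreducible of dimension $\delta$, and
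\begin{equation}\label{MP}
(1\times\nu)^*\CM\simeq(q\times\lambda\sigma)^*\CP\quad\text{on }G_b\times V.
\end{equation}
\end{lem}

\begin{proof}
We first work over $\overline K$, which is uncountable. The map $\Pic(A)\to\Pic(G_b)$ is surjective. Its kernel is a countable subgroup of $\hat A$, coming from the characters of $H$. So each $\CL_x$ has a well-defined class in the N\'eron--Severi group of $A$.

Let $F'$ be the normalization of an irreducible component of $F$. Every line bundle on a normal $H$-variety is linearizable. Hence $\CL$ descends from $G_b\times F'$ to a line bundle $\overline\CL$ on $A\times F'$. It follows that the class of $\CL_x$ is constant on each component of $F$, and therefore on $F$. By Borel's theorem, $F$ has an $H$-fixed point. Since stabilizers are affine, its orbit map factors through a finite map $A\to F$. Thus the class is ample. Let $\lambda$ be twice the associated polarization; it is canonical, hence defined over $K$.

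The family $\overline\CL\otimes[-1]^*\overline\CL^{-1}$ defines a morphism $\sigma':F'\to\hat A$ such that $\CM$ pulls back to $(q\times\sigma')^*\CP$. For $t\in G_b$, the bundle $\CL_{tx}$ is the translate of $\CL_x$ by $t$. Hence $\sigma'(tx)-\sigma'(x)-\lambda q(t)$ takes only countably many values, and so it vanishes identically.

Take a connected component of $F'\times_{\hat A,\lambda}A$. It is finite \'etale over $F'$ and maps equivariantly to $A$. It therefore has the form $G_b\times^HV_0$, where $V_0$ is normal of dimension $\delta$. As $H$ is connected, $V_0$ is irreducible.

All these data are defined over a finite extension of $K$. Their disjoint union over the components of $F$, regarded as a $K$-scheme, is the required $V$.
\end{proof}

Let $\BX\subset A(\overline K)$ be the countable Galois-stable subgroup of those $t$ for which $q^*\CP_{\lambda(t)}$ is torsion. By \eqref{MP}, geometric points $v,v'$ of $V$ satisfy
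\begin{equation}\label{position}
\overline{\nu(v)}=\overline{\nu(v')}\iff\sigma(v)-\sigma(v')\in\BX,
\end{equation}
where the difference is taken in $A$.

\begin{lem}\label{dimension}
Let $S\to B$ have fibers of dimension at most $s$. Let $\CN\in\Pic(G\times_BS)$ and let $N$ be a nonzero integer. Suppose that $Z\subset S\times_BX$ is closed and that $\CN_y\otimes\CM_x^N$ is torsion at every geometric point $(y,x)$ of $Z$. Then $\dim Z_b\le s+\delta(b)$ for all $b$, and $\dim Z\le\dim B+s$.
\end{lem}

\begin{proof}
The position is constant on a geometric fiber of $Z\to S$. By \eqref{position}, $\sigma$ takes countably many values on the preimage of this fiber in $V$, hence finitely many. So the fiber has dimension at most $\delta(b)$. The last assertion follows from \eqref{delta}.
\end{proof}

\subsection{Equivariant models}

The next lemma holds for any smooth group scheme with connected fibers. We also apply it to $G\times_BG$.

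\begin{lem}\label{models}
\begin{enumerate}
\item[(a)] Let $Z$ be a projective $B$-scheme with a $G$-action. Let $U$ be a normal equidimensional $K$-scheme with a $G_b$-action and a finite equivariant map to $Z_b$. Then there is a $G$-variety $Y$, equivariant and projective over $Z$, whose components dominate $\overline b$ and whose fiber $Y_b$ is an equivariant resolution of $U$. If $U$ is nonsingular, then $Y_b=U$.
\item[(b)] Let $Y$ be a $G$-variety whose components dominate $\overline b$. Let $L\in\Pic(Y)$, and let $\CN\in\Pic(G\times_BY)$ be trivial along the zero section. If $\mu^*L\simeq\pr^*L\otimes\CN$ holds over $b$, then it holds on $G\times_BY$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), normalize $Z$ in $U$ and take the functorial resolution \cite[Theorem 3.36]{Ko}. Both operations commute with the smooth maps $\mu$ and $\pr$, so the action lifts.

For (b), the quotient of the two sides is given by a divisor which dominates no component of $Y$. Since $\pr$ is smooth with geometrically irreducible fibers, this divisor is pulled back from $Y$. Restriction to the zero section shows that its class is trivial.
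\end{proof}

We call $Y$ in (a) a \emph{model} of $U$.

\section{Fourier cycles and the diagonal}\label{sec2}

In this section we introduce the Fourier cycles, prove their vanishing property, and show that they generate the diagonal.

\subsection{Fourier vanishing}

If $S\to B$ has fibers of dimension at most $s$, we say that a class in $\Chow_{\dim X+s-k}(X\times_BS)$ has \emph{level} $k$. We view it as a correspondence from $S$ to $X$. For $S=X$ we take $s=g$. The level is then the codimension in $X\times_BX$, and classes of negative level vanish.

\begin{defn}
A \emph{Fourier datum} consists of a connected $(G\times_BG)$-variety $W$, a projective equivariant morphism $\pi=(\pi_1,\pi_2):W\to X\times_BX$, and a line bundle $L$ on $W$ such that the two actions satisfy
\[
\mu_1^*L\simeq\pr^*L\otimes\pi_2^*\CM,\qquad\mu_2^*L\simeq\pr^*L\otimes\pi_1^*\CM.
\]
With $\ell=c_1(L)$, the classes $\pi_*(\ell^m\cap[W])$ for $m\ge0$ are called \emph{Fourier cycles}.
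\end{defn}

The transpose of a Fourier cycle is a Fourier cycle. The sheaves $R^j\pi_*L^N$ are semi-invariant in either factor, with multiplier $\CM^N$, and
\[
\tau(R\pi_*L^N)=\pi_*(e^{N\ell}\td(W)).
\]
Taking the coefficient of $N^m$ and using Lemma \ref{calculus}(a), we see that Fourier cycles lie in $\SI(X,X)$.

\begin{prop}\label{FV}
Let $\gamma\in\SI(X,S)$ have level $k$, and let $w$ be a Fourier cycle of level $j$. If $j+k<2g$, then $w\circ\gamma=0$.
\end{prop}

\begin{proof}
Write $w=\pi_*(\ell^m\cap[W])$ and $\gamma=\sum c_i\tau(\CE_i)$ with $\CE_i$ semi-invariant. For $N\ne0$, consider the direct image of $\CE_i\otimes^L_{\CO_X}R\pi_*L^N$ on $S\times_BX$. By Lemmas \ref{support} and \ref{dimension}, its support has dimension at most $\dim B+s$. By \eqref{RR}, the class
\[
\pi_*(e^{N\ell}\td(W))\circ\bigl(\td(X)^{-1}\cap\gamma\bigr)
\]
therefore vanishes in dimensions greater than $\dim B+s$. This class is a polynomial in $N$, so the same is true of its coefficient of $N^m$. The component of that coefficient in dimension $\dim B+s+(2g-j-k)$ is $w\circ\gamma/m!$.
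\end{proof}

\subsection{Balanced cycles}

Call a closed subset of $X\times_BX$ \emph{balanced} if $\bar x=\bar y$ at all of its geometric points $(x,y)$. By Lemma \ref{dimension}, its fiber over $b$ has dimension at most $g+\delta(b)$, and its own dimension is at most $\dim X$.

Let $\CZ$ be the $\BQ$-vector space of cycles of dimension $\dim X$ with balanced support, taken without any equivalence relation. The composition of two balanced subsets is balanced. So refined composition makes $\CZ$ a unital algebra, with a homomorphism $z\mapsto[z]$ to $\Corr^0_B(X,X)$. Write $|z|\subset B$ for the image of the support of $z$. If $b$ is a generic point of $|z|$, then $g+\codim b\le g+\delta(b)$, so $b$ is relevant.

Fix a relevant point $b$. Choose a model $\CV$ of the scheme $V$ of Lemma \ref{structure}, and replace $V$ by $\CV_b$. Now $V$ is nonsingular and $\nu$ is projective and surjective; the other properties are unchanged. Let $u$ be the correspondence from $A_E$ to $X$ given by $V$. Identities ``near $b$'' are understood over a sufficiently small Zariski neighborhood of $b$, on which $A_E$ and $V$ spread out to smooth projective schemes over $\overline b$.

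Let $R$ be the algebra of Galois-invariant matrices with rows and columns indexed by $E(\overline K)$ and entries in the group ring $\BQ[\BX]$. We identify its elements with linear combinations of graphs of translations in $A_E\times A_E$. Let $R_0$ be the corresponding algebra with entries in $\BQ$. Write $r\mapsto r_0$ for the augmentation $R\to R_0$, and $I$ for its kernel. For $r\in R$ put
\[
\Xi(r)=u\circ r\circ\tp u=(\nu\times\nu)_*(\sigma\times\sigma)^*r.
\]
This is a cycle of dimension $g+\delta$ on $F\times F$.

\begin{lem}\label{local}
\begin{enumerate}
\item[(a)] Near $b$, the correspondence $\tp u\circ u$ is an element $\Omega\in R$, and $\Xi(r)\circ\Xi(r')=\Xi(r\Omega r')$ as cycles.
\item[(b)] If $z\in\CZ$ is supported over $\overline b$ near $b$, then its fiber $z_b$ lies in $\Xi(R)$.
\item[(c)] If $m>\dim X$ and $r\in I^m$, there is $z\in\CZ$ with $|z|\subset\overline b$, $z_b=\Xi(r)$, and $[z]=0$.
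\end{enumerate}
\end{lem}

\begin{proof}
(a) The refined composition $\tp u\circ u$ is supported on the image of $V\times_FV$. By \eqref{position}, this image lies in a finite union of graphs of translations by elements of $\BX$. Over $K$, the composition has dimension $g-\codim b=a$, which is the dimension of these graphs. So it is an element of $R$. The second assertion is associativity of refined composition: the supports involved have dimension at most $g+\delta$, so the identity holds for cycles.

(b) Work over $\overline K$, and let $Z$ be a component of $z_b$. It has dimension $g+\delta$. By \eqref{position}, it lies in the image of $(\sigma\times\sigma)^{-1}(\Gamma)$ for one such graph $\Gamma$. This preimage is irreducible of dimension $a+2\delta=g+\delta$. Hence $\Xi(\Gamma)$ is a nonzero multiple of $[Z]$. Now average over the Galois group.

(c) The entries of $r$ lie in the $m$-th power of the augmentation ideal. By linearity we may assume that $r$ is the trace, from a finite extension $K'/K$, of a matrix whose only nonzero entry is
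\[
\prod_{l=1}^m([t_l]-1),\qquad t_l\in\BX,
\]
in some place $(i,j)$. Let $V_i,V_j$ be the corresponding components of $V_{K'}$. Enlarging $K'$, we may assume that there are a finite equivariant map $A_{K'}\to F$ and an integer $N>0$ such that each $q^*\CP_{\lambda(Nt_l)}$ is trivial over $K'$.

Let $G_b$ act on $\hat A$ through $N\lambda q$. The fibers of the isogeny $N\lambda$ define a finite equivariant map from $\hat A_{K'}$ to a symmetric power of $F$. Applying Lemma \ref{models}(a) to the relative symmetric power of $X$, we obtain a model $Y$ of $\hat A_{K'}$. Its dimension is at most $\dim X$.

Next take models of $V_j\times_{K'}\hat A_{K'}$ and $V_i\times_{K'}\hat A_{K'}$ over $\CV\times_BY$, with $G$ acting on the second factor. Extend $(\sigma\times1)^*\CP$ to the first model and its inverse to the second. Let $\mathcal G^+$ and $\mathcal G^-$ be the derived direct images of these line bundles on $X\times_BY$. By \eqref{MP}, the symmetry of $\lambda$, and Lemma \ref{models}(b), their homology sheaves are semi-invariant in $Y$, with multipliers $\CM^N$ and $\CM^{-N}$. Similarly, an extension $L_l$ of $\CP|_{t_l\times\hat A}$ to $Y$ is semi-invariant with trivial multiplier.

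For $J\subset\{1,\dots,m\}$, let $\mathcal K_J$ be the direct image on $X\times_BX$ of
\[
\mathcal G^+\otimes^L_{\CO_Y}\mathcal G^-\otimes\bigotimes_{l\in J}L_l.
\]
By Lemma \ref{support}, its support is balanced, and it lies over $\overline b$. Let $z_J\in\CZ$ be the cycle of $\mathcal K_J$ in dimension $\dim X$. The direct image of $\CP$ on $A$ has length one and sits at the origin in degree $a$ \cite{Mu}. Hence $(z_J)_b$ is $(-1)^a$ times the image under $\Xi$ of the trace of the graph of $\sum_{l\in J}t_l$ in place $(i,j)$. Thus
\[
z=(-1)^a\sum_J(-1)^{m-|J|}z_J
\]
satisfies $z_b=\Xi(r)$.

Finally, $\prod_l(e^{c_1(L_l)}-1)=0$ on $Y$, because $m>\dim Y$. Therefore $\sum_J(-1)^{|J|}\tau(\mathcal K_J)=0$. The component of this identity in dimension $\dim X$ says that $[z]=0$.
\end{proof}

The point of (c) is that the cycle remains balanced over the boundary of $\overline b$. This allows an induction on supports.

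For $\xi\in\Corr^0_B(X,X)$, let $\mathrm n_b(\xi)\in R_0$ be the matrix by which $\tp u\circ\xi\circ u$ acts on the degree zero cohomology of $A_E\otimes\overline K$. If $z$ is as in Lemma \ref{local}(b) and $z_b=\Xi(r)$, then $\mathrm n_b([z])=\Omega_0r_0\Omega_0$.

\begin{lem}\label{reduce}
Let $z\in\CZ$ be supported over $\overline b$ near $b$, and suppose that $\mathrm n_b([z])=0$. Then a positive power of $z$ is rationally equivalent to some $z'\in\CZ$ with $|z'|\subset|z|$ and $b\notin|z'|$.
\end{lem}

\begin{proof}
We may assume $b\in|z|$. Write $z_b=\Xi(r)$. Then $\Omega r\Omega\in I$, so
\[
(z^{2m+1})_b=\Xi\bigl(r(\Omega r\Omega r)^m\bigr)\in\Xi(I^m).
\]
For large $m$, subtract the cycle given by Lemma \ref{local}(c).
\end{proof}

\subsection{The diagonal}

Let $\CA\subset\Corr^0_B(X,X)$ be the span of all nonempty products of elements $v\circ w$, where $v$ and $w$ are Fourier cycles whose levels add up to $2g$.

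\begin{lem}\label{zeta}
Let $b$ be relevant and $M\in R_0$. There is $\zeta_{b,M}\in\CZ$, supported over $\overline b$, such that $[\zeta_{b,M}]\in\CA$ and $\zeta_{b,M}$ is homologically equivalent to $u\circ M\Omega_0M\circ\tp u$ near $b$, on the geometric fiber. In particular,
\[
\mathrm n_b([\zeta_{b,M}])=\Omega_0M\Omega_0M\Omega_0.
\]
\end{lem}

\begin{proof}
Take a model of $V\times_KV$ over $\CV\times_B\CV$ for the group $G\times_BG$. Its components $W_\epsilon$ are indexed by the points $\epsilon$ of $E\times_KE$, and have dimension $\dim\overline b+2g$. Extend $(\sigma\times\lambda\sigma)^*\CP$ to a line bundle $L$ on this model. By \eqref{MP}, the symmetry of $\lambda$, and Lemma \ref{models}(b), each $(W_\epsilon,L)$ is a Fourier datum. Its $m$-th Fourier cycle has level $m+\delta$. Put
\[
\FF^\pm=\sum_\epsilon M_\epsilon\,\pi_*(e^{\pm\ell}\cap[W_\epsilon]),
\]
and let $\zeta$ be the component of $\FF^-\circ\FF^+$ in dimension $\dim X$. It consists of the terms of total degree $2a$ in $\ell$, and it lies in $\CA$.

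For $N\ne0$, compose the kernels $\sum M_\epsilon R\pi_*(L^{\pm N}|_{W_\epsilon})$ in $K$-theory. By Lemma \ref{support}, the result is a combination of sheaves with balanced supports over $\overline b$. So the component of its Riemann--Roch class in dimension $\dim X$ is represented by an element of $\CZ$ supported over $\overline b$. By \eqref{RR}, this component is a polynomial in $N$. Its coefficient of $N^{2a}$ involves no Todd class for dimension reasons, and equals $\zeta$. By interpolation, $\zeta$ is also represented by an element of $\CZ$ supported over $\overline b$.

Near $b$ we have $\FF^\pm=u\circ(M\otimes e^{\pm\ell_A})\circ\tp u$, where $\ell_A=c_1((1\times\lambda)^*\CP)$. On the cohomology of $A$, translations act trivially, and $e^{-\ell_A}\circ e^{\ell_A}$ acts by $(-1)^a\deg\lambda$. Dividing $\zeta$ by this constant gives $\zeta_{b,M}$.
\end{proof}

\begin{prop}\label{diagonal}
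The class $[\Delta]$ lies in $\CA$.
\end{prop}

\begin{proof}
Consider the cycles $z\in\CZ$ with $[z]\in[\Delta]+\CA$. This set contains $\Delta$ and is closed under products. Choose $z$ in it with $|z|$ minimal.

Suppose that $z\ne0$, and let $b$ be a generic point of $|z|$. Write $z_b=\Xi(r)$ and put $z_1=z^2-\zeta_{b,r_0}$. Then $z_1$ belongs to the same set, and $|z_1|\subset|z|$. Moreover $\mathrm n_b([z_1])=0$, by Lemmas \ref{local}(a) and \ref{zeta}. Now Lemma \ref{reduce} contradicts minimality. Hence $z=0$, which proves the claim.
\end{proof}

\section{Projectors and their realizations}\label{sec3}

In this section we prove Theorems \ref{thm2}, \ref{thm3}, and \ref{thm4}.

\subsection{Projectors and cup-product}

By Proposition \ref{diagonal}, $[\Delta]$ is a linear combination of products
\[
v_1\circ w_1\circ\cdots\circ v_r\circ w_r
\]
of Fourier cycles, where $v_i$ has some level $k_i$ and $w_i$ has level $2g-k_i$. By Proposition \ref{FV}, such a product vanishes unless $0\le k_1\le\dots\le k_r\le2g$. Grouping the terms according to $k_1$, we obtain
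\begin{equation}\label{ak}
[\Delta]=\sum_{k=0}^{2g}a_k.
\end{equation}
Here each term of $a_k$ has a Fourier cycle of level $k$ on the left, and one of level at most $2g-k$ on the right. Put $p_k=a_0+\dots+a_k$. Proposition \ref{FV} gives
\begin{equation}\label{absorb}
p_k\circ\gamma=\gamma\quad\text{for all }\gamma\in\SI(X,S)\text{ of level at most }k.
\end{equation}
Applying this to the leftmost factors of $p_k$, we get $p_l\circ p_k=p_k$ for $k\le l$. In particular each $p_k$ is a projector.

Let $v,v'$ be Fourier cycles of levels $i\le k$ and $j\le l$. By Lemma \ref{calculus}(c),
\[
[\Delta^{\mathrm{sm}}]\circ(v\times v')=\Delta_X^!(v\times v')\in\SI(X,X\times_BX).
\]
This class has dimension $\dim X+2g-i-j$, so it has level $i+j$ for $s=2g$. By \eqref{absorb} it is killed by $[\Delta]-p_{k+l}$. Hence
\[
([\Delta]-p_{k+l})\circ[\Delta^{\mathrm{sm}}]\circ(p_k\times p_l)=0,
\]
which is Theorem \ref{thm2}(b).

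The first assertion of Theorem \ref{thm3} is \eqref{absorb} together with Lemma \ref{calculus}(a). A summand with the same property receives all Fourier cycles of level at most $k$, so it contains $P_kh(X)$. The last assertion follows from \eqref{absorb}, because $c_k(T_X)$ preserves $\SI(X,X)$ and raises the level by $k$.

As in \cite[Section 2.1]{MSY2}, the projectors $\tilde p_k=p_k\circ p_{k+1}\circ\dots\circ p_{2g}$ have the same images as the $p_k$. They satisfy $\tilde p_k\circ\tilde p_l=\tilde p_l\circ\tilde p_k=\tilde p_k$ for $k\le l$. So the differences $\mathfrak r_k=\tilde p_k-\tilde p_{k-1}$ are orthogonal projectors, and they define the motives $h_k(X)$. To finish the proof of Theorem \ref{thm2}, it remains to identify the realization of $p_k$.

\subsection{Homological realization}

Let $b$ be a closed point. For a variety with a $G_b$-action and $\eta\in H_1(G_b,\BQ)$, pulling back by the action and taking the slant product with $\eta$ gives an antiderivation $\iota_\eta$ of degree $-1$ of its cohomology. These operators anticommute. Let $e_\eta\in H^1(F)$ be the slant product of $c_1(\CM)$ with $\eta$.

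By \eqref{MP}, the number $\iota_{\eta'}e_\eta\in H^0(F)=\BQ$ is, up to sign, the Riemann form of $\lambda$ evaluated on the images of $\eta,\eta'$ in $H_1(A)$. This pairing has rank $2a$. We may therefore choose operators $\iota_1,\dots,\iota_{2a}$ and classes $e_1,\dots,e_{2a}$ of the above form such that, on $H^*(F)$,
\[
\iota_ie_j+e_j\iota_i=\delta_{ij}.
\]

\begin{lem}\label{cliff}
A nonzero homogeneous class in $H^*(F)$ killed by all the $\iota_i$ has degree at most $2\delta(b)$. Every graded subspace stable under the $\iota_i$ and the $e_i$ is generated, under the $e_i$, by such classes.
\end{lem}

\begin{proof}
If $\beta$ is such a class, then $\iota_{2a}\cdots\iota_1(e_1\cdots e_{2a}\beta)=\pm\beta$. So $\deg\beta+2a\le2g$. The second assertion is the structure of modules over the split Clifford algebra.
\end{proof}

\begin{prop}\label{stalk}
The image of a Fourier cycle of level $k$ in the stalk $H^m(F)$ is zero for $m>k+\delta(b)$.
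\end{prop}

\begin{proof}
The cycle $v=\pi_*(\ell^r\cap[W])$ acts on stalks by $v(\alpha)=\pi_{2*}(\ell^r\cup\pi_1^*\alpha)$, where $\pi_{2*}$ is the stalk of the Gysin morphism of $\pi_2$. It raises degrees by $2k-2g$.

Use the second action on $W$. By smooth base change along $\mu$, the map $\pi_{2*}$ commutes with $\iota_\eta$. Also $\iota_\eta\pi_1^*=0$ and $\iota_\eta\ell=\pi_1^*e_\eta$. Therefore $\iota_{\eta_1}\cdots\iota_{\eta_j}v(\alpha)$ vanishes for $j>r$, and otherwise is a multiple of
\[
\pi_{2*}\bigl(\ell^{r-j}\cup\pi_1^*(e_{\eta_1}\cdots e_{\eta_j}\alpha)\bigr).
\]
Suppose that $v(\alpha)$ is nonzero of degree $m$. Then $\alpha$ has degree $m+2g-2k$, so the displayed class vanishes for $j>2k-m$. On the other hand, repeated use of Lemma \ref{cliff} gives a nonzero contraction of $v(\alpha)$ of length $j=\max(0,m-2\delta(b))$. Hence $m-2\delta(b)\le2k-m$.
\end{proof}

Put $\mathcal K=Rf_*\BQ_X$. By Proposition \ref{stalk}, the $m$-th cohomology sheaf of $p_k\mathcal K$ is supported where $\delta\ge m-k$. By \eqref{delta}, this locus has dimension at most $\dim B+k-m$. Hence
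\[
p_k\mathcal K\in{}^{\Fp}D^{\le k+\dim B}.
\]
By \eqref{ak}, every term of $\tp([\Delta]-p_k)$ has a Fourier cycle of level at most $2g-k-1$ on the left. The same argument shows that the image of this projector lies in ${}^{\Fp}D^{\le2g-k-1+\dim B}$. Transposition corresponds to Verdier duality under $\mathbb D\mathcal K\simeq\mathcal K[2\dim X]$. Thus
\[
([\Delta]-p_k)\mathcal K\in{}^{\Fp}D^{\ge k+1+\dim B}.
\]
So $p_k\mathcal K$ is the perverse truncation, and Theorem \ref{thm2} is proved. \qed

\subsection{Proof of Theorem \ref{thm4}}

By the decomposition theorem \cite{BBD}, we have $\bigoplus_j{}^{\Fp}\CH^j(\mathcal K)=\bigoplus_b\CH_b$, where $\CH_b$ has strict support $\overline b$.

\medskip\noindent\textbf{Step 1.} \emph{If $\CH_b\ne0$, then $b$ is relevant and $\zeta_{b,1}$ acts invertibly on $\CH_b$.}

Take a general closed point of $\overline b$, and let $F$ now be the fiber over it. Let $X'$ be the preimage of a transversal slice of dimension $c=\codim b$. The stalk of $\CH_b$ is the image of the intersection form
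\[
\kappa:H_{2g+2c-*}(F)=H_F^*(X')\to H^*(F).
\]
Indeed, the map from costalk to stalk vanishes on the cohomology of every simple summand not supported at the point.

The map $\kappa$ commutes with the $e_i$, and also with the $\iota_i$, since $G$ acts on $X'$. Its image lies in degrees at least $2c\ge2\delta(b)$. By Lemma \ref{cliff}, the image is zero unless $c=\delta(b)$. In that case it is generated under the $e_i$ by its part of degree $2c$, which is spanned by the classes of the components of $F$. Since $\nu^*e_i\in\sigma^*H^1(A)$, the image of $\kappa$ equals the image of
\[
u=\kappa\,\nu_*\sigma^*:H^*(A_E)\to H^{*+2c}(F).
\]
The intersection form is nondegenerate on this image. Hence $\ker u=\ker(\tp u\circ u)=\ker\Omega_0$. By Lemma \ref{zeta}, $\zeta_{b,1}$ acts on $H^*(A_E)/\ker\Omega_0$ as $\Omega_0^2$. This is invertible, because $\Omega_0$ is a rational symmetric matrix.

\medskip\noindent\textbf{Step 2.} \emph{For $z\in\CZ$, the class $[z]$ is algebraic over $\BQ$.}

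We use Noetherian induction on $|z|$. Let $b$ be a generic point of $|z|$. As $R_0$ is finite-dimensional, some nonzero polynomial in $z$ without constant term is killed by $\mathrm n_b$. By Lemma \ref{reduce}, a power of it is rationally equivalent to an element of $\CZ$ with smaller support. The claim follows.

\medskip\noindent\textbf{Step 3.} Let $\mathcal B$ be the intersection of $\CA$ with the image of $\CZ$. It is a unital algebra containing the classes $[\zeta_{b,1}]$. It preserves the filtration $P_\bullet h(X)$, by Proposition \ref{FV} and \eqref{absorb}.

By Step 1, a polynomial in $\zeta_{b,1}$ without constant term acts as the identity on $\CH_b$. It acts as zero on $\CH_{b'}$ unless $b'\in\overline b$. By induction on $\dim\overline b$, the projector onto $\CH_b$ is therefore induced by some $x_b\in\mathcal B$ supported over $\overline b$.

We lift these projectors to orthogonal idempotents $\varepsilon_b\in\mathcal B$, one at a time. Let $\varepsilon$ be the sum of those already constructed, and put $x=(1-\varepsilon)x_b(1-\varepsilon)$. By Step 2, $x$ is algebraic, so $x\BQ[x]$ contains an idempotent $\varepsilon_b$ with the same action on perverse cohomology. We treat the generic point of $B$ last, and assign to it $1-\varepsilon$.

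Since the $\varepsilon_b$ preserve the filtration, the classes $\mathfrak r_k\circ\varepsilon_b\circ\mathfrak r_k$ are orthogonal projectors with sum $\mathfrak r_k$. They define the motives $h_{k,b}(X)$. \qed

\section{Lagrangian fibrations and Hitchin systems}\label{sec4}

\subsection{Lagrangian fibrations}\label{sec4.1}

Let $f:X\to B$ be a projective Lagrangian fibration with connected fibers, with $X$ and $B$ nonsingular. By \cite[Theorem A and Section 3]{dCKS}, there is a smooth commutative group scheme over $B$ which acts faithfully on each fiber of $f$. Its Lie algebra is $T^*B$, acting by Hamiltonian vector fields. Let $G$ be its identity component. The stabilizers are affine, as for every faithful action of an algebraic group on a connected scheme.

We recall the standard proof of \eqref{delta}. The orbit of a point $x\in X_b$ fixed by the affine part of $G_b$ has dimension at most $\dim A_b$. Its dimension is also the rank of $df$ at $x$. By Sard's theorem, the locus where $\dim A_b\le i$ therefore has dimension at most $i$. Since $\dim B=g$, this is \eqref{delta}. Theorems \ref{thm2}, \ref{thm3}, and \ref{thm4} thus apply to $f$.

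\subsection{Proof of Theorem \ref{thm1}}

We show that the filtration of \cite{MSY2} coincides with ours. Put $M=M_{n,d}$, $c=\binom n2$, and $g'=g+c$.

We first recall the construction in \cite[Sections 1--3]{MSY2}. There is a moduli space $M'$ of parabolic Higgs bundles, smooth over a line $T$ of ordered residue eigenvalues, with a projective Hitchin map $M'\to B'$. Over a dense open subset $T^\circ\subset T$, it is the compactified Jacobian of a family of integral planar curves of genus $g'$. Over $0\in T$ we have a fibration $M'_0\to B'_0$ with fibers of dimension $g'$, an inclusion $B\subset B'_0$, and a diagram
\[
M\xleftarrow{\ \varpi\ }\widetilde M\xrightarrow{\ \iota\ }M_0'.
\]
Here $\varpi$ is a flag bundle of relative dimension $c$, and $\iota$ is a closed embedding of codimension $c$.

Let $\FF_i$ and $\FF_j^{-1}$ be the components of codimension $i$ and $j$ of the Fourier transform and its inverse over $T^\circ$. We use the same symbols for their specializations to $0$. With indices normalized so that $0\le k\le2g$, the projectors are
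\begin{equation}\label{MSYp}
\Fp_k=\pm\frac1{n!}\sum_{i\le k+c}\tp[\widetilde M]\circ\FF_i\circ\FF^{-1}_{2g'-i}\circ[\widetilde M],
\end{equation}
and $\Fq_{k+1}$ is the same sum taken over $i>k+c$.

Let $G'\to B'$ be the relative $\Pic^0$ of the spectral curves; see \cite[Section 2]{dC}. It acts on $M'$ by tensor product, since the parabolic flag is a chain of subsheaves on the spectral curve. For $b\in B$, the ordinary spectral curve maps to the parabolic one by a finite map which is an isomorphism away from finitely many points. So $G'|_B$ surjects, with affine kernel, onto the $\Pic^0$ of the ordinary spectral curves. Through this map it acts on $M$, and $\varpi$ and $\iota$ are equivariant. By the $\delta$-regularity of the Hitchin system \cite[Theorem A]{dCFFM}, the triple $(M,G'|_B,B)$ is an Ng\^o fibration. Let $p_k$ be its projectors from Theorem \ref{thm2}.

\begin{lem}\label{extend}
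The classes $\FF_i$ and $\tp\FF_j^{-1}$ over $T^\circ$ extend to classes in $\SI(M',M')$ over $B'$.
\end{lem}

\begin{proof}
The eigenvalues of the residue give sections through the smooth locus of the spectral curves over $T^\circ$. Use one of them to identify the compactified Jacobians of all degrees. By their construction in \cite[Section 4]{MSY1}, both $\FF$ and $\tp\FF^{-1}$ then have the form
\[
\pm\,e^{D_1+D_2}\cdot t\cdot\tau(\CE).
\]
Here $\CE$ is Arinkin's sheaf \cite{Ar} or its dual. The class $t$ is a product of Todd classes, and their inverses, of the tangent bundles of the two factors and of the base. The $D_i$ are $\BQ$-divisors on the two factors, numerically trivial on the generic fiber.

The sheaf $\CE$ is reflexive of rank one on the normal relative square over $T^\circ$. Let $Z$ be the normalization of the closure of this square in $M'\times_{B'}M'$, and extend $\CE$ to a reflexive sheaf on $Z$. Over the generic point of $B'$, it is a Poincar\'e bundle, hence semi-invariant. Its multiplier extends to a line bundle on the nonsingular scheme $G'\times_{B'}M'$, trivial along the zero section. Lemma \ref{models}(b) shows that the extended sheaf is semi-invariant on the regular locus of $Z$. By reflexivity it is semi-invariant on $Z$, and so is its direct image on $M'\times_{B'}M'$.

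In the same way, a multiple of each $D_i$ extends to a semi-invariant line bundle on $M'$. We conclude by Lemma \ref{calculus}(a).
\end{proof}

Apply Lemma \ref{calculus}(b), over the base $B'$, to the pullback along $\widetilde M\to M'$ and the pushforward along $\varpi$. Pullback along $M'_0\to M'$ is the specialization map. Hence, with $S=M_0'|_B$,
\[
\tp[\widetilde M]\circ\FF_i\in\SI(M,S),\qquad \tp[\widetilde M]\circ\tp\FF_j^{-1}\in\SI(M,S).
\]
The first class has dimension $\dim M_0'+g'-i-c=\dim M+g'-(i-c)$. So, for $s=g'$, the two classes have levels $i-c$ and $j-c$. Now \eqref{absorb} and \eqref{MSYp} give
\[
p_k\circ\Fp_k=\Fp_k,\qquad p_{2g-k-1}\circ\tp\Fq_{k+1}=\tp\Fq_{k+1}.
\]
By Proposition \ref{FV} we have $\tp p_{2g-k-1}\circ p_k=0$. The second identity therefore implies $\Fq_{k+1}\circ p_k=0$. Thus $\Fp_k$ and $p_k$ have the same image, and Theorem \ref{thm1} follows from Theorem \ref{thm2}(b). \qed

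\section{Questions}\label{sec5}

Proposition \ref{FV} comes from an upper bound on the dimension of a support, so it controls the cup-product from one side only. A bound from the other side must use more than the group action, in view of the examples in \cite{BMSY}. The following question includes the conjecture for Hitchin systems recalled in the introduction of \cite{MSY2}.

\begin{question}
For a Lagrangian fibration, can the canonical filtration of Theorem \ref{thm2} be split so that the cup-product sends $h_k(X)\times h_l(X)$ to $h_{k+l}(X)$?
\end{question}

The sheaf-theoretic splittings of \cite{MSY4} rely on an index theorem for deformation quantizations, which takes values in cohomology. We do not know a substitute for it in Chow groups.

\end{document}
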